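\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\K}{\mathbb K}
\newcommand{\e}{\varepsilon}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\tU}{\tilde U}
\newcommand{\bu}{\bar u}
\newcommand{\rf}{\mathsf r}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Compactness of solutions to the Yamabe problem\\ for real-analytic metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

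Let $(M^n,g)$ be a closed, connected, smooth Riemannian manifold with $n\ge3$, and put $p=\frac{n+2}{n-2}$. By the work of Yamabe, Trudinger, Aubin and Schoen (see \cite{LP}), the conformal class of $g$ contains a metric of constant scalar curvature. This paper is about the set of all such metrics. For $1<q\le p$, let $\mathcal M_q$ be the set of solutions of
\begin{equation}\label{yam}
-L_gu=n(n-2)u^q,\quad u>0\quad\mbox{on }M,\qquad L_g=\Delta_g-\tfrac{n-2}{4(n-1)}R_g .
\end{equation}
We assume that $-L_g$ is a positive operator, since otherwise $\mathcal M_q$ is empty. We say that \emph{compactness holds} if, for every $q_0>1$ and every integer $l\ge 0$, there is a constant $C$ such that
\begin{equation}\label{cpt}
u\ge C^{-1},\qquad \|u\|_{C^l(M)}\le C\qquad\mbox{for all }u\in\mathcal M_q,\ \ q_0\le q\le p .
\end{equation}

Schoen conjectured that compactness holds unless $(M,g)$ is conformally diffeomorphic to the standard sphere, and he proved it for locally conformally flat manifolds \cite{S}. Low dimensions were treated by Li and Zhu \cite{LZhu}, Druet \cite{D}, Marques \cite{M1}, and Li and Zhang \cite{LZ2,LZ3}. Khuri, Marques and Schoen \cite{KMS} reached $n\le24$, given the positive mass theorem. For smooth metrics the conjecture is false in every dimension $n\ge25$, by Brendle \cite{B2} and Brendle and Marques \cite{BM}. Gong and Li \cite{GL} showed that even the volumes of the solutions can be unbounded.

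Let $W_g$ be the Weyl tensor, and write
$$\W=|W_g|+|\nabla W_g| .$$
Li and Zhang \cite{LZ2} proved compactness in all dimensions when $\W>0$ on $M$. The method of \cite{KMS} allows derivatives of $W_g$ up to order $5$ in this condition if $n\le29$, and up to order $3$ if $n\le51$. The examples of Marques \cite{M2} and of Gong, Li and Matos \cite{GLM} show that these orders, and the order $1$ for $n\ge52$, cannot be increased.

All these counterexamples are built with cutoff functions. We show that this is unavoidable: for real-analytic metrics Schoen's conjecture is true in every dimension, with no hypothesis on the Weyl tensor or on the energy.

\begin{thm}\label{t1}
Let $(M^n,g)$, $n\ge3$, be a closed, connected, real-analytic Riemannian manifold which is not conformally diffeomorphic to the standard sphere. Then compactness holds.
\end{thm}

Theorem \ref{t1} and the theorem of Li and Zhang are special cases of one statement. Let $1=\mathsf m_0\le \mathsf m_1\le\cdots$ be a logarithmically convex sequence with $\mathsf m_{j+1}\le C^{j+1}\mathsf m_j$. The associated \emph{Denjoy--Carleman class} consists of the smooth functions which locally satisfy $|\partial^\beta\varphi|\le C^{|\beta|+1}|\beta|!\,\mathsf m_{|\beta|}$ for all $\beta$. The class is \emph{quasianalytic} if $\sum \mathsf m_{j-1}/(j\mathsf m_j)=\infty$. The real-analytic class is quasianalytic, and so is the larger class with $\mathsf m_j=\prod_{i\le j}\log(i+e)$. The Gevrey classes are not.

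\begin{Def}\label{tame}
A point $\bar\xi\in M$ is \emph{tame} if there are a smooth metric $g'$ conformal to $g$, a chart around $\bar\xi$ and a quasianalytic class $\mathcal C$ with the following property. For every $N$ there is a symmetric matrix function $g_N$ of class $\mathcal C$ such that
$$\sum_{|\beta|\le n}|\partial^\beta(g'-g_N)|\le C_N\W^N\qquad\mbox{in some neighborhood of }\bar\xi .$$
\end{Def}

\begin{thm}\label{t2}
Let $(M^n,g)$, $n\ge3$, be a closed, connected, smooth Riemannian manifold which is not conformally diffeomorphic to the standard sphere. If every point is tame, then compactness holds. In particular, compactness holds if each $\bar\xi\in M$ satisfies one of the following:

$1^\circ$. Near $\bar\xi$, the metric is conformal to a real-analytic or quasianalytic metric.

$2^\circ$. Near $\bar\xi$, $\W\ge c\dist(\cdot,\bar\xi)^N$ for some $c>0$ and $N\ge0$.
\end{thm}

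In case $1^\circ$ one takes $g_N=g'$, and in case $2^\circ$ one takes Taylor polynomials of $g$. The hypothesis of Li and Zhang is $2^\circ$ with $N=0$. Theorem \ref{t2} allows isolated zeros of $\W$ of any finite order. This is consistent with the order-two examples of \cite{GLM}, where $\W$ vanishes to infinite order along a line through the blow-up point.

Among Denjoy--Carleman classes, quasianalyticity is exactly the right condition.

\begin{thm}\label{t3}
Let $n\ge25$, and let $\mathcal C$ be a Denjoy--Carleman class. Compactness holds for all closed, connected $(M^n,g)$ of class $\mathcal C$ other than the conformal sphere if and only if $\mathcal C$ is quasianalytic.
\end{thm}

\begin{rem}
For $n\le24$, Theorems \ref{t1} and \ref{t2} follow from \cite{KMS} and the positive mass theorem, so the new range is $n\ge25$. Our proof works for $n\ge10$. The positive mass theorem is due to Schoen and Yau for $n\le7$ and to Witten for spin manifolds. For all dimensions we refer to Brendle and Wang \cite{BW}, where earlier work is described, together with the usual reduction and rigidity arguments in \cite{LP}. We need it only at points where $\nabla^jW_g=0$ for all $j\le[\frac{n-6}2]$.
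\end{rem}

\begin{rem}
Estimate (\ref{cpt}) includes the subcritical equations. Hence the Leray--Schauder degree of all solutions equals $-1$ under the hypotheses of Theorem \ref{t2}, exactly as in \cite[Corollary 1.1]{LZ2}.
\end{rem}

Here is the idea of the proof. A bubble has a center $\xi$ and a scale $\e$, and the curvature acts on it through a reduced energy $-f(\xi,\e)$. The earlier compactness theorems rest on the inequality $\e\partial_\e f>0$, which can fail for $n\ge25$. We use instead that $f>0$. This holds in all dimensions by Brendle's test function estimate \cite{B1}. A positive analytic function which tends to zero along an analytic arc is eventually monotone on it. So one would like to differentiate along the sequence of bubbles, rather than in the direction $\e\partial_\e$.

The number of bubbles is not bounded a priori, so we have no such arc. As a substitute we use a derivation on a field of sequences, namely Robinson's field of asymptotic numbers (see \cite{TW}). In Section 3 we select one bubble and one direction in which $f$ increases, such that no other bubble lies behind the chosen one. The selection is in the spirit of the ultrametric fixed point theorem of Prie\ss-Crampe \cite{PC}. In Section 2 we show that this configuration is impossible for any smooth metric. That argument combines reflection in spheres, which is the main tool of \cite{LZ2}, with a Lyapunov--Schmidt reduction of the kind used in \cite{AM,B2}. Section 4 proves Theorem \ref{t3}, whose negative half is a short consequence of the gluing results in \cite{B2,BM}. The appendices contain the properties of $f$ and a Liouville type lemma.

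\section{Main estimates}

From now on $n\ge10$. Fix $\bar\xi\in M$, a chart around it, and a small closed coordinate ball $\Omega$ centered at $\bar\xi$. Let $\G=n(n-2)(-L_g)^{-1}$, with kernel $G$. Its Euclidean counterpart is $\Gamma(x,y)=n|\Sp^{n-1}|^{-1}|x-y|^{2-n}$, and square brackets denote the action of a kernel. To allow a conformal change of $g$, we study positive solutions of
\begin{equation}\label{eq}
u_k=\G[F^{\tau_k}u_k^{q_k}],\qquad 0\le\tau_k=p-q_k\to0,
\end{equation}
where $F$ is a fixed positive smooth function. We usually drop the index $k$, and we write $\alpha=\frac2{q-1}$.

For $\xi$ near $\Omega$ we use the conformal normal coordinates of \cite[Theorem 5.1]{LP}. Thus $x$ denotes normal coordinates at $\xi$ for a metric $g_\xi=\kappa_\xi^{4/(n-2)}g$ such that
$$\kappa_\xi=1+O(|x|^2),\qquad g_\xi=\exp(h),\qquad \operatorname{tr}h=O(|x|^n).$$
These objects depend smoothly on $\xi$. For $2\le j\le n-2$, the homogeneous Taylor term $h^{(j)}$ of $h$ is trace free and satisfies $h^{(j)}x=0$. Its coefficients are universal real-analytic functions of the $j$-jet of $g$ at $\xi$ in the fixed chart. After multiplying $g$ by a constant, we may assume that the coordinates $x$ cover the ball $B_2$. We put $r=|x|$ in $B_1$ and $r=1$ on the rest of $M$.

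We need two facts about $G$. The first, proved in Appendix A, is
\begin{equation}\label{green}
\begin{aligned}
\frac{G(x,y)}{\Gamma(x,y)}&=e^{O(|x|)}\frac{G(0,y)}{\Gamma(0,y)}=e^{O(|x|+|y|)}&&(x,y\in B_1),\\
G(x,y)&=e^{O(|x|)}G(0,y)&&(|x|\le\tfrac12,\ y\notin B_1).
\end{aligned}
\end{equation}
The second is that $G$ is comparable to $\dist^{2-n}$. By (\ref{eq}), this gives
\begin{equation}\label{mean}
\frac1{|B|}\int_Bu\le C\inf_Bu\qquad\mbox{for every geodesic ball }B.
\end{equation}
The same inequality holds for positive superharmonic functions on $\R^n$.

Let
$$U(y)=(1+|y|^2)^{-\frac{n-2}2},\qquad Y(y)=\frac{(2y,|y|^2-1)}{1+|y|^2}\in\Sp^n,$$
and put $U_\e(x)=\e^{-\frac{n-2}2}U(x/\e)$ and $Y_\e(x)=Y(x/\e)$. We call $U_{\e'}(\cdot-x')$ the \emph{standard solution with parameter} $(x',\e')\in\R^{n+1}_+$, and we give $\R^{n+1}_+$ its hyperbolic metric. As a function on $M$, $Y_\e$ is set equal to $e_{n+1}$ outside $B_1$.

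Fix a radial cutoff function $\chi$ which is supported in $B_{1/2}$ and equals $1$ on $B_{1/4}$. For $P=(\xi,\e)$ define, in the coordinates at $\xi$,
$$\rho_P=\chi\kappa_\xi^pU_\e^p,\qquad \Theta_P=\rho_PY_\e .$$
For a unit vector $\sigma=(\bar\sigma,\sigma_{n+1})\in\R^{n+1}$ let $\partial_\sigma=\e(\bar\sigma\cdot\partial_\xi+\sigma_{n+1}\partial_\e)$. Here $\bar\sigma$ is regarded as a tangent vector at $\xi$ by means of the coordinates $x$. The next proposition is proved in Appendix A.

\begin{prop}\label{LS}
For small $\e$ there are $\tU=\tU_P>0$ and $\lambda=\lambda_P\in\R^{n+1}$, smooth in $P$, which satisfy
\begin{equation}\label{LSeq}
\tU=\G[\tU^p+\lambda\cdot\Theta_P],\qquad\int_M\Theta_P\tU=0,
\end{equation}
and have the following properties.

(a) $\tU$ is comparable to $\e^{\frac{n-2}2}(\e+r)^{2-n}$ on $M$, and $\tU=e^{O(\e+r)}U_\e$ in $B_1$. Moreover $|\lambda|\le C\e$ and $|\Theta_P|+|\partial_\sigma\Theta_P|\le C\tU^p$. For every $\theta<1$,
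$$\partial_\sigma\log\tU=\tfrac{n-2}2\,\sigma\cdot Y_\e+O(\e^\theta)\qquad\mbox{on }M.$$

(b) Let $d\mu=\tU^{p+1}dV_g$, $K\varphi=\G[\tU^p\varphi]/\tU$ and $\bar Y=\Theta_P/\tU^p$. Then $K$ is symmetric in $L^2(\mu)$, and $\|K\varphi\|_\infty\le C\|\varphi\|_{L^n(\mu)}$. If bounded functions $z,\N$ and a vector $\lambda'$ satisfy
$$z=K(pz+\N-\lambda'\cdot\bar Y),\qquad\int\bar Yz\,d\mu=0,$$
then $\|z\|_{L^1(\mu)}+|\lambda'|\le C\|\N\|_{L^1(\mu)}$.
\end{prop}

The \emph{reduced function} is
$$f(P)=\int_{\R^n}U^{p+1}-\int_M\tU_P^{p+1}.$$

Let $\delta_0,\e_0>0$ be small constants, depending only on $(M,g)$ and $F$. Write $u^P(y)=\e^\alpha u(\e y)$ in the coordinates at $\xi$. We call $P\in\Omega\times(0,\e_0]$ a \emph{bubble} of $u$ if
$$\int_M\Theta_Pu=0,\qquad\int_{|y|<1/\e}U^p\,|u^P-U|\,dy\le\delta_0 .$$
This definition allows many smaller bubbles to sit on top of $P$.

\begin{lem}\label{bub}
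(i) If $P=(\xi,\e)$ and $P'$ are distinct bubbles, then $|P'-P|\ge c\e$.

(ii) If $P_k\to(\bar\xi,0)$ and $u_k^{P_k}\to U$ in $L^1_{loc}(\R^n)$, then $u_k$ has a bubble at distance $o(\e_k)$ from $P_k$.
\end{lem}

\begin{proof}
For a function $w$ on $\R^n$ let $\Phi_w(x',\e')=\int U_{\e'}^p(x-x')w(x)\,dx$. Then
\begin{equation}\label{Phi}
\e'\nabla\Phi_w=\tfrac{n+2}2\int(U_{\e'}^pY_{\e'})(x-x')\,w(x)\,dx,
\end{equation}
and $\Phi_U$ has a nondegenerate maximum at $(0,1)$. Express $P'$ in the coordinates at $\xi$, rescaled by $\e$. Near $(0,1)$, the map
$$P'\mapsto\tfrac{n+2}2\,\e^{\alpha-\frac{n-2}2}\int_M\Theta_{P'}u$$
differs from $\e'\nabla\Phi_U$ in $C^1$ by at most $C\int U^p|u^P-U|+C\e$. In case (ii) this bound tends to zero, because (\ref{mean}) controls the tail of the integral. Both assertions now follow from the inverse function theorem.
\end{proof}

Fix $P=(\xi,\e)$. We identify a nearby pair $(\xi',\e')$ with $(x',\e')$, where $x'$ is the coordinate of $\xi'$ in the chart at $\xi$. For a unit vector $\sigma$ with $\sigma_{n+1}>0$ let
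$$\ell_\sigma(x',\e')=2\e\,\bar\sigma\cdot x'+\sigma_{n+1}(|x'|^2+\e'^2-\e^2),\qquad H_\sigma=\{\ell_\sigma<0\}\subset\R^{n+1}_+ .$$
The set $H_\sigma$ is a half-ball whose spherical boundary passes through $P$ with outer normal $\sigma$. Its base is the ball $B_\sigma=\{\sigma\cdot Y_\e<0\}\subset\R^n$, with center $x_\sigma=-\e\bar\sigma/\sigma_{n+1}$ and radius
$$R=\e/\sigma_{n+1}.$$
The main result of this section holds for every smooth metric.

\begin{thm}\label{main}
Let $P_k\to(\bar\xi,0)$ be bubbles of solutions $u_k$ of (\ref{eq}). Let $\sigma=\sigma_k$ be unit vectors with $\sigma_{n+1}>0$ and $R\le\e^\gamma$, for a fixed $\gamma>0$. Put $\delta=\sigma_{n+1}|\log\e|^{-3}$. Suppose that $H_{\sigma'}$ contains no bubble of $u_k$ whenever $|\sigma'|=1$ and $|\sigma'-\sigma|\le\delta$. Then
$$\partial_\sigma f(P_k)<\e_k^{\,n-1}\qquad\mbox{for large }k.$$
\end{thm}

We first pass to a Euclidean equation. In the chart at $\xi$, with $c_k=F(\xi)^{\tau/(q-1)}\to1$, define
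$$\bu(x)=c_k\int_{B_1}\Gamma(x,y)\frac{G(0,y)}{\Gamma(0,y)}F^\tau u^q\,dV_g+c_k\int_{M\setminus B_1}G(0,y)F^\tau u^q\,dV_g .$$
This is a positive superharmonic function on $\R^n$. By (\ref{green}),
\begin{equation}\label{flat}
\bu=c_ke^{O(|x|)}u,\qquad-\Delta\bu=n(n-2)Q\bu^q,\qquad Q=e^{O(|x|)}\qquad\mbox{in }B_{1/2}.
\end{equation}
Let $x^*$ be the inversion of $x$ in $\partial B_\sigma$, and let $\bu^*(x)=(R/|x-x_\sigma|)^{n-2}\bu(x^*)$ be the Kelvin transform.

\begin{prop}\label{refl}
Suppose that $\xi\to\bar\xi$, that $R\to0$, and that $H_\sigma$ contains no bubble of $u_k$. Let $0<\theta<1$ and $\omega(x)=(\e+|x|)^\theta$. Then, with $C$ independent of $k$,
\begin{equation}\label{reflest}
\dist(\cdot,\partial B_\sigma)^2\,\bu^{q-1}\le C,\qquad\bu\le\bu^*+C\omega\bu\qquad\mbox{in }B_\sigma .
\end{equation}
\end{prop}

\begin{proof}
Write $B=B_\sigma$ and $\varrho(x)=(R^2-|x-x_\sigma|^2)/(2R)$. The function $\varrho$ is $1$-Lipschitz in $B$ and comparable to $\dist(\cdot,\partial B)$, and $\varrho(x)\le\e+|x|$. Let $d$ be the distance of the hyperbolic metric $\varrho^{-2}dx^2$. Let $G_B$ be the Dirichlet Green's function of $B$, normalized like $\Gamma$. Then
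$$\cosh d(x,y)=1+\frac{|x-y|^2}{2\varrho(x)\varrho(y)},\qquad G_B=\Big(1-\tanh^{n-2}\frac d2\Big)\Gamma\le Ce^{-d}\,\Gamma .$$
The first formula gives $|x-y|\le Ce^{d}\varrho(x)$, and hence $\omega(y)\le Ce^{\theta d(x,y)}\omega(x)$.

\medskip\noindent{\bf Step 1.} \emph{The first estimate in (\ref{reflest}).}
Suppose that $\max_B\varrho^\alpha\bu\to\infty$ along a subsequence, and let $x_k$ be a maximum point. Rescale at $x_k$ by $\bu(x_k)^{-1/\alpha}=o(\varrho(x_k))$. The rescaled functions converge to $U$ by the theorem of Caffarelli, Gidas and Spruck \cite{CGS}. Lemma \ref{bub} then gives a bubble in $H_\sigma$, which is a contradiction.

It follows that $\bu$ satisfies a uniform Harnack inequality on hyperbolic balls of any fixed radius $T$. Also $\Gamma[1_B\bu^q]\le2\bu$, since $\bu$ is superharmonic on $\R^n$. Therefore
\begin{equation}\label{tail}
\begin{aligned}
\int_{d(x,y)\ge T}G_B(x,y)\,\omega\bu^q\,dy&\le Ce^{-(1-\theta)T}(\omega\bu)(x),\\
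\int_{d(x,y)\le T}G_B(x,y)\,\omega\bu^q\,dy&\le C_T(\varrho^2\bu^{q-1})(x)\,(\omega\bu)(x).
\end{aligned}
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{An integral inequality for $w=\bu-\bu^*$.}
Let $Q_*=(1-C|x^*|)^+$ with $C$ large. Since $q\le p$, we have $-\Delta\bu^*\ge n(n-2)Q_*(\bu^*)^q$ in $B$ in the sense of distributions. By convexity, $(\bu^*)^q\ge\bu^q-q\bu^{q-1}w$. As $w=0$ on $\partial B$, it follows that
$$w\le G_B[qQ_*\bu^{q-1}w]+G_B[(Q-Q_*)\bu^q].$$
Let $B'=B(x_\sigma,R/2)$. In $B\setminus B'$ we have $|x^*-x|\le4\varrho(x)$, so $|Q-Q_*|\le C\omega$. In $B'$ we have $|Q-Q_*|\le CR^2/|x-x_\sigma|$ and $\omega\ge cR$, and $\bu$ is comparable to a constant. Moreover $G_B[1_{B'}R/|\cdot-x_\sigma|]\le CG_B[1_{B'}]$. Thus
\begin{equation}\label{wineq}
w\le G_B[q\bu^{q-1}w^+]-G_B[qQ_*\bu^{q-1}w^-]+CG_B[\omega\bu^q].
\end{equation}

\medskip\noindent{\bf Step 3.} \emph{Blow-up at a worst point.}
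Suppose that $\Lambda=\max_Bw/(\omega\bu)\to\infty$ along a subsequence, and let $x_k$ be a maximum point. Put $\Lambda'=\Lambda\omega(x_k)$, so that $\Lambda'\le1$. By (\ref{wineq}),
$$\Lambda\,(\omega\bu)(x_k)\le(q\Lambda+C)\,G_B[\omega\bu^q](x_k).$$
Hence (\ref{tail}), with $T$ large, gives $(\varrho^2\bu^{q-1})(x_k)\ge c$.

Rescale at $x_k$ by $s=\varrho(x_k)$, so that $\bu$ becomes $s^\alpha\bu(x_k+s\,\cdot)$, and keep the same notation. Along a subsequence, $B$ converges to a ball or half-space $\Sigma$. Also $\bu\to u_\infty>0$ in $L^1_{loc}(\R^n)$, almost everywhere, and in $C^1_{loc}(\Sigma)$. The limit satisfies $-\Delta u_\infty\ge n(n-2)u_\infty^p$ on $\R^n$, with equality in $\Sigma$.

The functions $w^+/\Lambda'$ are bounded by $\omega\bu/\omega(0)$. Let $\zeta_0$ be a local weak$^*$ limit of them, and let $\zeta=G_\Sigma[pu_\infty^{p-1}\zeta_0]$. Then $\zeta_0\le\omega_\infty u_\infty$, where $\omega_\infty$ is continuous, $\omega_\infty(0)=1$ and $\omega_\infty\le Ce^{\theta d(0,\cdot)}$. By (\ref{tail}) we may pass to the limit in (\ref{wineq}). We obtain $\zeta_0\le\zeta$ and, at the origin,
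\begin{equation}\label{origin}
u_\infty(0)+\limsup\frac{G_B[qQ_*\bu^{q-1}w^-](0)}{\Lambda'}\le\zeta(0).
\end{equation}
In particular $\zeta\not\equiv0$, and Lemma \ref{liou} in Appendix B applies. Its first alternative would give a bubble in $H_\sigma$, by Lemma \ref{bub}. So the second alternative holds. That is, $\zeta_0=\zeta>0$ and $u_\infty\le u_\infty^*$ in $\Sigma$, and $u_\infty$ agrees in $\Sigma$ with a standard solution whose parameter $P_\infty$ lies on the limiting hemisphere.

Now $\zeta\le\omega_\infty u_\infty$ gives $\zeta(0)\le u_\infty(0)$. By (\ref{origin}),
\begin{equation}\label{wminus}
G_B[Q_*\bu^{q-1}w^-](0)=o(\Lambda').
\end{equation}
Fatou's lemma gives $u_\infty^*\le u_\infty$ in $\Sigma$. Hence $u_\infty$ equals this standard solution on all of $\R^n$.

\medskip\noindent{\bf Step 4.} \emph{The position of the new bubble.}
By Lemma \ref{bub} there is a bubble $P'$ which converges to $P_\infty$ in the rescaled variables. Let $\Phi=\Phi_{\bu}$ in these variables. Then $\Phi\to\Phi_{u_\infty}$ in $C^2_{loc}$, so $\Phi$ is geodesically concave near $P_\infty$.

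In the original variables, $P'=(x',\e')$ with $|x'|+\e'\le C(\e+|x_k|)$. The coordinates centered at $x'$ differ from $x-x'$ by $O\big((|x'|+|x-x'|)|x-x'|\big)$. Compare $\int\Theta_{P'}u=0$ with (\ref{Phi}), using (\ref{flat}) and (\ref{mean}). This gives
\begin{equation}\label{gradPhi}
|\nabla\Phi(P')|\le C(\e+|x_k|)=o(\Lambda').
\end{equation}

Let $P''$ be the hyperbolic projection of $P'$ to the hemisphere which bounds $H_\sigma$, and let $\mathbf n$ be the outer normal there. Let $U''$ and $Y''$ be the functions $U$ and $Y$ with parameter $P''$. Then $U''$ equals its Kelvin transform, while $\mathbf n\cdot Y''$ is odd under the inversion and negative in $B$. By (\ref{Phi}),
$$\partial_{\mathbf n}\Phi(P'')=-\tfrac{n+2}2\int_B(U'')^p\,|\mathbf n\cdot Y''|\,(w^+-w^-).$$
The integral of the $w^+$ term is at least $c\Lambda'$, since $\zeta_0>0$. To estimate the $w^-$ term, note that
$$U''|\mathbf n\cdot Y''|\le C\varrho(y)(1+|y|)^{-n}\le CG_B(0,y),\qquad(U'')^{p-1}\le C\bu^{q-1}.$$
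The last inequality holds because superharmonicity gives $\bu\ge cU$. So the region $\{Q_*\ge\frac12\}$ contributes $o(\Lambda')$, by (\ref{wminus}). In the remaining region we use $w^-\le\bu^*$. Its contribution is at most $C\int_{|y|\ge c/s}U^p\bu\le Cs^2=o(\Lambda')$. Hence $\partial_{\mathbf n}\Phi(P'')\le-c\Lambda'$.

Since $P'\notin H_\sigma$, the point $P'$ lies on the geodesic ray which leaves $P''$ in the direction $\mathbf n$. By concavity, $|\nabla\Phi(P')|\ge c\Lambda'$. This contradicts (\ref{gradPhi}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $\partial_\sigma f(P)\ge\e^{n-1}$ along a subsequence. Define $z$, $J$, $\N$ and $m$ by
\begin{gather*}
\e^{\alpha-\frac{n-2}2}u=\tU(1+z),\qquad J=\big(F^{-1}\e^{\frac{n-2}2}\tU\big)^{-\tau},\\
\N=J(1+z)^q-1-pz,\qquad m=\tau+\int|\N|\,d\mu .
\end{gather*}
Equations (\ref{eq}) and (\ref{LSeq}) read $1+z=K(J(1+z)^q)$ and $1=K(1+\lambda\cdot\bar Y)$. Since $P$ is a bubble,
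\begin{equation}\label{zeq}
z=K(pz+\N-\lambda\cdot\bar Y),\qquad\int\bar Yz\,d\mu=\int\bar Y\,d\mu=0 .
\end{equation}

\medskip\noindent{\bf Step 1.} \emph{Bounds in terms of $m$.}
The constants in this step do not depend on $\delta_0$. We have $J\ge1-C\tau$, and therefore $\N\ge-C\tau$. The symmetry of $K$ gives $\int J(1+z)^qd\mu=\int(1+z)\,d\mu$, that is, $\int\N\,d\mu=(1-p)\int z\,d\mu$. By the definition of a bubble and (\ref{mean}), $\|z\|_{L^1(\mu)}\le C\delta_0$ for large $k$. Hence $m\le C\delta_0$. By Proposition \ref{LS}(b),
\begin{equation}\label{L1}
\|z\|_{L^1(\mu)}+|\lambda|\le Cm .
\end{equation}
From (\ref{zeq}) we get $z^-\le pKz^-+Cm$, so that
$$\|z^-\|_\infty\le C\|z^-\|_\infty^{1-\frac1n}m^{\frac1n}+Cm .$$
Thus $z\ge-Cm$. We can therefore fix a constant $A$ such that
$$\Psi(J,z)=J(1+z)^q-1-(p-Am)z$$
is nondecreasing in both variables in the range $J\ge\min_MJ$, $z\ge\min_Mz$. We also write $\Psi=\N+Amz$ for the resulting function on $M$. With $\Xi=|\N|+|z|+m$, direct calculation gives
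\begin{equation}\label{Xi}
|\Psi|+(1+z)\partial_z\Psi+\tau J\partial_J\Psi\le C\,\Xi,\qquad\int\Xi\,d\mu\le Cm .
\end{equation}

\medskip\noindent{\bf Step 2.} \emph{A Pohozaev type identity.}
Let $\phi=\partial_\sigma\log\tU$. Differentiation of (\ref{LSeq}) gives
$$\phi=K\big(p\phi+\partial_\sigma\lambda\cdot\bar Y+\tU^{-p}\lambda\cdot\partial_\sigma\Theta_P\big),\qquad\int\bar Y\phi\,d\mu=-\int_M\tU\,\partial_\sigma\Theta_P .$$
Pair the first equation with $1=K(1+\lambda\cdot\bar Y)$. The result is $(p-1)\int\phi\,d\mu=2\lambda\cdot\int\bar Y\phi\,d\mu$. Hence
$$\partial_\sigma f=-(p+1)\int\phi\,d\mu=-n\lambda\cdot\int\bar Y\phi\,d\mu .$$
In particular $m\ge c|\lambda|\ge c\e^{n-1}$. Pairing with (\ref{zeq}) instead, and using $|\lambda|\le C\e$, we obtain
\begin{equation}\label{poh}
\int\phi\,\N\,d\mu=-\tfrac1n\partial_\sigma f+O(\e m).
\end{equation}

Fix $\theta\in(0,1)$ with $\theta>1-\gamma$, and let $r_1=R^{1/(2n)}$. Then $\e^\theta+\e/r_1=o(\delta)$. For $|\sigma'-\sigma|\le\delta$ we have $|\sigma'\cdot Y_\e|\le C\e/(\e+|x|)+C\sigma_{n+1}$, and so
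\begin{equation}\label{small}
\omega\,|\sigma'\cdot Y_\e|\le C(\e^\theta+r_1^\theta\sigma_{n+1})=o(\delta)\qquad\mbox{for }|x|\le r_1 .
\end{equation}
Define $\hat Y:M\to\Sp^n$ by $\hat Y=Y_\e$ for $r\le r_1$ and $\hat Y=e_{n+1}$ for $r>r_1$. Let $\nu$ be the image of the signed measure $\Psi\,d\mu$ under $\hat Y$.

By Proposition \ref{LS}(a), $\phi=\frac{n-2}2\sigma\cdot\hat Y+o(\delta)$. Also
$$\int\sigma\cdot\hat Y\,z\,d\mu=\int\sigma\cdot(\hat Y-\bar Y)\,z\,d\mu=o(\delta).$$
Here we use (\ref{small}) on $\{r\le r_1\}$, and the bound $\int_{r>r_1}|z|\,d\mu\le C(\e/r_1)^2$, which follows from (\ref{mean}). Since $\partial_\sigma f>0$, identity (\ref{poh}) gives
\begin{equation}\label{force}
\int_{\Sp^n}\sigma\cdot Y\,d\nu\le o(\delta m),
\end{equation}
where $Y$ now denotes the variable on $\Sp^n$.

\medskip\noindent{\bf Step 3.} \emph{Reflection of $\nu$.}
Let $\sigma'$ be a unit vector with $|\sigma'-\sigma|\le\delta$, and let $\rf_{\sigma'}$ be the orthogonal reflection in $\sigma'^\perp$. Under $Y_\e$, this reflection corresponds to the inversion $x\mapsto x^*$ in $\partial B_{\sigma'}$. We claim that
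\begin{equation}\label{claim}
\int_{\{\sigma'\cdot Y>0\}}\sigma'\cdot Y\;d(\rf_{\sigma'}\nu-\nu)^+=o(\delta m).
\end{equation}

Let $x\in B_{\sigma'}$ with $|x^*|\le r_1$. Since $U_\e^*=U_\e$, we have $U_\e(x)\ge U_\e(x^*)$, and so $|x|\le|x^*|$. Proposition \ref{refl}, (\ref{flat}) and Proposition \ref{LS}(a) give
$$1+z(x)\le e^{C\omega(x^*)}(1+z(x^*)),\qquad J(x)\le e^{C\tau\omega(x^*)}J(x^*).$$
The function $\Psi(J,z)$ is monotone, linear in $J$ and convex in $z$. So (\ref{Xi}) yields $\Psi(x)-\Psi(x^*)\le C\omega(x^*)\Xi(x)$. Furthermore $d\mu=e^{O(\omega)}U_\e^{p+1}dx$, and $U_\e^{p+1}dx$ is invariant under the inversion. By (\ref{small}) and (\ref{Xi}), these points contribute $o(\delta m)$ to (\ref{claim}).

It remains to consider the cap around $e_{n+1}$ which corresponds to $|x^*|>r_1$. There $\sigma'\cdot Y\le C\sigma_{n+1}$. Since $\Psi\ge-Cm$, the mass of $\nu^-$ on the cap is at most $Cm(\e/r_1)^n$. The measure $\rf_{\sigma'}\nu$ on the cap comes from the ball $B(x_{\sigma'},CR^2/r_1)$. On $B(x_{\sigma'},R/2)$, both $\tU$ and $J(1+z)^q$ are comparable to constants, by (\ref{reflest}) and the Harnack inequality. Also $|\Psi|\le C(1+J(1+z)^q)\le C(1+|\N|)$. Hence the mass of $|\rf_{\sigma'}\nu|$ on the cap is at most
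$$C(R/r_1)^n\big((\e/R)^n+m\big)\le C\big(\e^{\frac12}+R^{n-\frac12}\big)m,$$
where we used $m\ge c\e^{n-1}$. This proves (\ref{claim}).

\medskip\noindent{\bf Step 4.} \emph{The limit of $\nu/m$ is uniform.}
By (\ref{claim}),
\begin{equation}\label{tv}
0\le\int_{\{\sigma'\cdot Y>0\}}\sigma'\cdot Y\;d|\nu-\rf_{\sigma'}\nu|=\int_{\Sp^n}\sigma'\cdot Y\,d\nu+o(\delta m).
\end{equation}
Let $b_1,\dots,b_n$ be an orthonormal basis of $\sigma^\perp$, and let $\sigma_i^\pm=\sigma\cos\delta\pm b_i\sin\delta$. Then $\sigma_i^++\sigma_i^-=2\sigma\cos\delta$. So (\ref{force}) shows that both sides of (\ref{tv}) are $o(\delta m)$ for $\sigma'=\sigma$ and for $\sigma'=\sigma_i^\pm$.

Every $\varphi\in C^1(\Sp^n)$ satisfies $|\varphi\circ\rf_{\sigma'}-\varphi|\le C\|\varphi\|_{C^1}|\sigma'\cdot Y|$. For the above $\sigma'$ it follows that
$$\int(\varphi\circ\rf_{\sigma'}-\varphi)\,d\nu=o(\delta m)\|\varphi\|_{C^1}.$$
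The map $\rf_{\sigma_i^+}\rf_\sigma$ is the rotation by the angle $2\delta$ in the plane of $\sigma$ and $b_i$. Pass to a subsequence along which $\sigma$ and the $b_i$ converge and $\nu/m$ converges weakly to a measure $\nu_\infty$. After division by $\delta m$, we see that $\nu_\infty$ is invariant under the limiting infinitesimal rotations. These generate $\mathfrak{so}(n+1)$. Hence $\nu_\infty$ is a multiple of the uniform measure.

\medskip\noindent{\bf Step 5.} \emph{Conclusion.}
Let $\Sp_-$ be the limit of the open hemispheres $\{\sigma\cdot Y<0\}$. By (\ref{reflest}), $z$ converges locally uniformly on $\Sp_-$, along a subsequence, to a function $z_\infty$. The function $U(1+z_\infty)$ solves $-\Delta w=n(n-2)w^p$.

If $m\to0$, then $z_\infty=0$ by (\ref{L1}). If $m\to m_\infty>0$, then $(1+z_\infty)^p-(p-Am_\infty)z_\infty$ is constant by Step 4. So $z_\infty$ is constant, and the equation forces it to be $0$ or $-1$. The value $-1$ is excluded by $\|z\|_{L^1(\mu)}\le C\delta_0$. Thus $z_\infty=0$ in both cases.

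On compact subsets of $\Sp_-$ we now have
$$\Psi=\tau\big(\log F(\bar\xi)-\log U\big)+o(|z|+m).$$
Since $\log U$ is not constant, Step 4 and (\ref{L1}) give $\tau/m\to0$ and $\nu_\infty=0$. On the other hand, $\N\ge-C\tau$ and (\ref{L1}) give
$$\nu(\Sp^n)\ge m-C\tau-CAm^2\ge m/2$$
for large $k$, provided that $\delta_0$ is small. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{t2}}

The following description of $f$ is proved in Appendix A. Let $n_0=[\frac{n-2}2]$. Let $\vartheta_j=1$ if $2j=n-2$, and $\vartheta_j=0$ otherwise. Put
$$E(\xi,\e)=\e^{n-2}+\sum_{j=2}^{n_0}|h^{(j)}(\xi)|^2\e^{2j}|\log\e|^{\vartheta_j}.$$

\begin{prop}\label{fprop}
(a) There are smooth functions $f_j$ and $f_*$ such that
$$f(\xi,\e)=\sum_{j=1}^{n-3}f_j(\xi)\e^j+\big(f_*(\xi)\log\e+f_{n-2}(\xi)\big)\e^{n-2}+\mathcal R,$$
where $|\mathcal R|+\e|\nabla\mathcal R|\le C_\gamma\e^{n-1-\gamma}$ for every $\gamma>0$. For $j\le n-3$, $f_j(\xi)$ is a universal real-analytic function of the $(n-3)$-jet of $g$ at $\xi$. Each of the terms $f_j\e^j$ and $f_*\e^{n-2}\log\e$ is $O(E)$.

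(b) If $(M,g)$ is not conformally diffeomorphic to the standard sphere, then $f\ge cE$ near $(\bar\xi,0)$.
\end{prop}

By the Harnack inequality and elliptic estimates, (\ref{cpt}) follows from an upper bound for $u$. Suppose then that $u_k\in\mathcal M_{q_k}$, with $q_k\ge q_0$, and that
$$\max_Mu_k=u_k(\xi_k^*)\to\infty,\qquad\xi_k^*\to\bar\xi .$$
By the Liouville theorems of \cite{GS} and \cite{CGS}, $q_k\to p$ and the rescalings of $u_k$ at $\xi_k^*$ converge to $U$. For $n\ge10$, Li and Zhang \cite[Theorem 1.2]{LZ2} proved that
$$|W_g|+|\nabla W_g|\,u_k^{-\frac2{n-2}}\le C_\gamma u_k^{-\frac4{n-2}+\gamma}\qquad\mbox{at }\xi_k^*$$
for every $\gamma>0$. In particular,
\begin{equation}\label{LZ}
\W(\xi_k^*)\le Cu_k(\xi_k^*)^{-\frac1{n-2}} .
\end{equation}

We now replace $g$ by the metric $g'$ of Definition \ref{tame}, and use the chart and the class $\mathcal C$ given there. We keep the letter $\W$ for the original function. The transformed solutions, still called $u_k$, satisfy (\ref{eq}). Let $t_k=u_k(\xi_k^*)^{-1/\alpha}$, and let $S_k$ be the set of bubbles of $u_k$. Since $u_k\le Ct_k^{-\alpha}$, every bubble has $\e\ge ct_k$. By Lemma \ref{bub}, $S_k$ is finite and contains a point $P_k^*=(\xi_k^*,t_k)+o(t_k)$.

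Fix a free ultrafilter on $\mathbb N$. In this section limits are taken along it, and inequalities are required only for $k$ in some member of it. For a sequence $x=(x_k)$ of numbers or vectors let
$$v(x)=\lim\frac{\log|x_k|}{\log t_k}\in[-\infty,\infty].$$
The real sequences with $v>-\infty$, taken modulo those with $v=\infty$, form a field $\K\supset\R$. The function $v$ is a valuation on $\K$ with value group $\R$.

This field is \emph{spherically complete}. That is, if $a_1<a_2<\cdots$ and $v(x^j-x^i)\ge a_i$ for $i<j$, then some $x$ satisfies $v(x-x^i)\ge a_i$ for all $i$. To see this, choose members $A_1\supset A_2\supset\cdots$ of the ultrafilter, with empty intersection, such that $|x_k^j-x_k^i|\le t_k^{a_i-1/j}$ for $i<j$ and $k\in A_j$. Then put $x_k=x_k^j$ for $k\in A_j\setminus A_{j+1}$.

\begin{lem}\label{der}
There are a sequence $\xi^0$ with $v(\xi^0-\xi^*)>0$ and an $\R$-linear derivation $D$ of $\K$ with $D\xi^0=0$, such that:

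(i) if $a\in\R$ and $v(x)\ge a$, then $v(Dx-ax)>a$;

(ii) if $v(\xi-\xi^0)>0$, then $D(f_j(\xi))=\nabla f_j(\xi)\cdot D\xi$ for $j\le n-3$.
\end{lem}

\begin{proof}
Let $\mathcal A$ be the ring of germs at $\bar\xi$ of functions of class $\mathcal C$. It contains the coordinates, and it is closed under differentiation and under composition with real-analytic functions. We use two facts, classical for analytic germs and due to Bierstone and Milman \cite[Theorems 6.1 and 6.3]{BiM} for quasianalytic ones. First, every decreasing sequence of germs of zero sets of elements of $\mathcal A$ is eventually constant. Second, every $\varphi\in\mathcal A$ with $\varphi(\bar\xi)=0$ satisfies a \L ojasiewicz inequality $|\varphi|\ge c\dist(\cdot,\{\varphi=0\})^N$ near $\bar\xi$.

Consider the ideal $\mathfrak p=\{\varphi\in\mathcal A:v(\varphi(\xi^*))>0\}$. Choose $\varphi_0\in\mathfrak p$ whose zero set $Z$ is minimal as a germ. Every $\varphi\in\mathfrak p$ vanishes on $Z$ near $\bar\xi$, because $\varphi_0^2+\varphi^2\in\mathfrak p$. Let $\xi_k^0$ be a point of $Z$ nearest to $\xi_k^*$. The \L ojasiewicz inequality gives $v(\xi^0-\xi^*)>0$. Thus $\varphi(\xi^0)=0$ for $\varphi\in\mathfrak p$, and $v(\varphi(\xi^0))=0$ for $\varphi\notin\mathfrak p$. The elements $\varphi(\xi^0)$, $\varphi\in\mathcal A$, therefore generate a subfield of $\{v\ge0\}$.

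Extend it to a maximal subfield $\mathbf k$ of $\{v\ge0\}$. A spherically complete field is maximal, hence henselian, and the residue characteristic here is zero. So $\mathbf k$ maps isomorphically onto the residue field. Consider the Hahn field $\mathbf k((t^\R))$ of formal series $\sum c_at^a$ with $c_a\in\mathbf k$ and well-ordered support in $\R$. Both this field and $\K$ are maximal immediate extensions of $\mathbf k(t^a:a\in\R)$. In residue characteristic zero such an extension is unique, by Kaplansky's theorem \cite{K} (compare \cite{TW}). We may therefore identify $\K$ with $\mathbf k((t^\R))$, and define
$$D\Big(\sum c_at^a\Big)=\sum a\,c_at^a .$$
This is a derivation which vanishes on $\mathbf k$ and satisfies (i). In particular $v(Dx)\ge v(x)$.

Let $v(\xi-\xi^0)>0$ and $\varphi\in\mathcal A$. The Taylor expansion of $\varphi(\xi)$ about $\xi^0$ has coefficients in $\mathbf k$, and its remainders have arbitrarily large valuation. Hence $D(\varphi(\xi))=\nabla\varphi(\xi)\cdot D\xi$.

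Finally, $v(\W(\xi))>0$ by (\ref{LZ}), since $\W$ is Lipschitz. Let $\varphi\in\mathcal A$ be obtained by substituting $g_N$ for $g$ in the universal expression for $f_j$. Then $|f_j-\varphi|+|\nabla(f_j-\varphi)|\le C\W^N$ near $\bar\xi$. So the difference of the two sides in (ii) has valuation at least $Nv(\W(\xi))$ for every $N$, and it is zero.
\end{proof}

Let $O=(\xi^0,0)$. We measure pairs $P=(\xi,\e)$ with the constant inner product $\langle\cdot,\cdot\rangle=g(\xi^0)\oplus d\e^2$. For $v(P-O)>0$ let
$$X(P)=\big(g(\xi^0)^{-1}g(\xi)D\xi,\ D\e\big).$$
Since $v(D\xi)>0$ and $g$ is Lipschitz, Lemma \ref{der}(i) gives
\begin{equation}\label{X}
v(P'-P)\ge a\quad\Longrightarrow\quad v\big(X(P')-X(P)-a(P'-P)\big)>a .
\end{equation}
Let $\eta=|\log t|^{-2}$ and $\psi(P)=\eta\,\e^2\log(\e^{-2})$.

\begin{lem}\label{select}
There are bubbles $P_k\in S_k$ and vectors $V_k$ with the following properties. We have $v(P-O)>0$, the number $a=v(\e)$ lies in $(0,1]$, $v(V-X(P))>a$, and
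\begin{equation}\label{min}
\psi(P')-\psi(P)+\langle V,P'-P\rangle+\frac a2|P'-P|^2\ge0\qquad\mbox{for all }P'\in S_k .
\end{equation}
\end{lem}

\begin{proof}
Call a pair $(P,a)$ \emph{good} if $P$ is a sequence of bubbles with $v(P-O)>0$, if $0<a\le v(\e)$, and if (\ref{min}) holds for some $V$ with $v(V-X(P))>a$. Note that $v(\e)\le1$ for every sequence of bubbles. We must find a good pair with $a=v(\e)$.

For $T\in\K^{n+1}$ with $v(T-O)>0$, and for $a'>0$, let $P[T,a']$ be a minimum point on $S_k$ of
$$\psi+\langle X(T),\cdot-T\rangle+\frac{a'}2|\cdot-T|^2 .$$
Here we have chosen representatives of $T$ and $X(T)$. We make two observations about $P'=P[T,a']$.

(A) If $v(P'-T)\ge a'$ and $v(T_{n+1})\ge a'$, then $(P',a')$ is good. Indeed, take $V'=X(T)+a'(P'-T)$ and use (\ref{X}).

(B) If $(P,a)$ is good, with vector $V$, and $a<a'$, then
$$\frac{a'-a}2\,|P'-P|\le|X(T)+a'(P-T)-V| .$$
This follows by combining (\ref{min}) with the minimality of $P'$.

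Good pairs exist. Take $T=O$ and $a'=v(P^*-O)\in(0,1]$. Then $X(O)=0$, and comparison with $P^*$ gives $v(P[O,a']-O)\ge a'$. So (A) applies.

Write $(P,a)\prec(P',a')$ if $a<a'$ and $v(P'-P)\ge a$. This is a strict partial order on good pairs. A chain without a largest element has a cofinal sequence $(P^j,a_j)$, with $a_j\uparrow a'\le1$. By spherical completeness there is $T$ with $v(T-P^j)\ge a_j$ for all $j$. In particular $v(T_{n+1})\ge a'$. Let $P'=P[T,a']$. By (B) and (\ref{X}), $v(P'-P^j)\ge a_j$ for all $j$, and so $v(P'-T)\ge a'$. By (A), $(P',a')$ is good, and it is an upper bound for the chain.

By Zorn's lemma there is a maximal good pair $(P,a)$. Suppose that $a<v(\e)$. Take $a'=\min\{v(\e),v(V-X(P))\}>a$ and $P'=P[P,a']$. Then (B) gives $v(P'-P)\ge a'$. By (A), $(P',a')$ is a larger good pair, which is impossible. Hence $a=v(\e)$.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{t2}]
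Let $P=(\xi,\e)$, $a$ and $V$ be given by Lemma \ref{select}. Put $\eta_1=\eta(\log\e^{-2}-1)$, so that $\eta\le\eta_1=o(1)$. Let $b=a+2\eta_1$. Regard a representative of $D\xi$ as a tangent vector at $\xi$, and define
$$R=b^{-1}\big(|D\xi|_g^2+b^2\e^2\big)^{1/2},\qquad\sigma=\frac{(D\xi,\,b\e)}{bR}.$$
Then $|\sigma|=1$ and $R=\e/\sigma_{n+1}$. Since $v(R)>0$, we have $R\le\e^\gamma$ for some $\gamma>0$.

\medskip\noindent{\bf Step 1.} \emph{The half-balls in Theorem \ref{main} contain no bubbles.}
The inequality $s\log s-s+1\ge(\sqrt s-1)^2$, with $s=\e'^2/\e^2$, gives
$$\psi(P')-\psi(P)\le\eta_1(\e'^2-\e^2)-\eta(\e'-\e)^2 .$$
Insert this in (\ref{min}). By Lemma \ref{der}(i), $V$ differs from $(g(\xi^0)^{-1}g(\xi)D\xi,\,a\e)$ by $O(t^{\gamma'}\e)$, for some $\gamma'>0$. By Lemma \ref{bub}(i), $\e\le C|P'-P|$ for every bubble $P'\ne P$. We obtain
$$g(\xi)(D\xi,\xi'-\xi)+\frac b2\big(|\xi'-\xi|^2+\e'^2-\e^2\big)\ge(\eta-Ct^{\gamma'})|P'-P|^2 .$$
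Only bubbles with $|P'-P|\le CR$ matter. For these, passing to the coordinates $x$ at $\xi$ changes the left side by $O(|\xi-\xi^0|+R)|P'-P|^2=o(\eta)|P'-P|^2$. Hence
$$\ell_\sigma(P')\ge c\,\eta\,\sigma_{n+1}|P'-P|^2 .$$
On the other hand $|\ell_{\sigma'}(P')-\ell_\sigma(P')|\le C|\sigma'-\sigma|\,|P'-P|^2$, and $\delta=\sigma_{n+1}|\log\e|^{-3}=o(\eta\sigma_{n+1})$. So $H_{\sigma'}$ contains no bubble if $|\sigma'-\sigma|\le\delta$.

\medskip\noindent{\bf Step 2.} \emph{The function $f$ increases in the direction $\sigma$.}
Let
$$\mathcal X=D\xi\cdot\partial_\xi+b\e\partial_\e=\frac{bR}\e\,\partial_\sigma,\qquad\Pi=\sum_{j=1}^{n-3}f_j(\xi)\e^j .$$
We have $D\e/\e=a+o(1)=b+o(1)$, and each term of $\Pi$ is $O(E)$. So Lemma \ref{der}(ii) gives $\mathcal X\Pi=D\Pi+o(E)$. Let $a_1=\min\{v(\Pi),(n-2)a\}$. Then $a_1>0$ and $a_1\ge v(E)$. By Lemma \ref{der}(i), $D\Pi=a_1\Pi+o(E)$.

For the remaining terms of $f$, Proposition \ref{fprop}(a) and $R\le\e^\gamma$ give
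$$\mathcal X(f-\Pi)=(n-2)a\,(f-\Pi)+o(E).$$
Here we used that $f_*\e^{n-2}=O(E/|\log\e|)$. If $a_1<(n-2)a$, then $f-\Pi=o(E)$. In both cases, therefore,
$$\mathcal Xf=a_1f+o(E)\ge c\,\e^{n-2},$$
by Proposition \ref{fprop}(b). Hence $\partial_\sigma f\ge c\e^{n-1}/R\ge\e^{n-1}$.

The conclusions of both steps hold along a subsequence on which $P_k\to(\bar\xi,0)$. This contradicts Theorem \ref{main}, and proves Theorems \ref{t2} and \ref{t1}.
\end{proof}

\section{Proof of Theorem \ref{t3}}

If $\mathcal C$ is quasianalytic, Theorem \ref{t2} applies. Suppose that it is not. We use the gluing result of Brendle \cite[Proposition 24]{B2} for $n\ge52$, and its counterpart in \cite{BM} for $25\le n\le51$. Put $l=4$ in the first case and $l=8$ in the second.

These results provide a trace-free symmetric matrix $\mathsf H$ of polynomials of degree $l$. Its lowest order part is $W_{iajb}x^ax^b$ for a nonzero algebraic Weyl tensor $W$. They also provide a constant $c>0$ with the following property. Let $0<\mu\le1$ and $0<\lambda\le\rho\le1$. Let $h$ be a smooth trace-free symmetric matrix function, supported in $B_1$, such that
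$$\|h\|_{C^2}\le c,\qquad h=\mu\lambda^l\mathsf H(x/\lambda)\ \mbox{ in }B_\rho,\qquad\rho^{2-n}\mu^{-2}\lambda^{n-2-2l}\le c .$$
Then the critical equation (\ref{yam}) for the metric $\exp(h)$ on $\R^n$ has a positive solution of finite energy, with $\sup_{B_\lambda}u\ge c\lambda^{\frac{2-n}2}$.

Choose disjoint balls $B(x_i,2\rho_i)\subset B_{1/2}$, $i\ge1$. The numbers $d_j=\min\{s,\mathsf m_{j-1}/(j\mathsf m_j)\}$ are nonincreasing, and their sum is less than $\rho_i$ if $s$ is small. By \cite[Theorem 1.4.2]{H}, there is a function $\chi_i\in C_c^\infty(B(x_i,2\rho_i))$, equal to $1$ on $B(x_i,\rho_i)$, with
$$|\partial^\beta\chi_i|\le\frac{C(n)^{|\beta|}}{d_1\cdots d_{|\beta|}}\le C_i\,C(n)^{|\beta|}|\beta|!\,\mathsf m_{|\beta|}.$$
Consider the norm $\|\varphi\|=\sup_{\beta,x}|\partial^\beta\varphi(x)|/\big((C(n)+1)^{|\beta|}|\beta|!\,\mathsf m_{|\beta|}\big)$. The polynomials $\lambda^l\mathsf H(x/\lambda)$ have bounded coefficients for $\lambda\le1$. Given $c'>0$, we can therefore choose $\mu_i\in(0,1]$ so small that
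$$h_i=\mu_i\,\chi_i\,\lambda_i^l\,\mathsf H\big((x-x_i)/\lambda_i\big)$$
satisfies $\|h_i\|\le2^{-i}c'$ for every $\lambda_i\le1$. We then choose $\lambda_i\le\rho_i$ with $\rho_i^{2-n}\mu_i^{-2}\lambda_i^{n-2-2l}\le c$.

The sum $h=\sum h_i$ is of class $\mathcal C$, and $\|h\|_{C^2}\le c$ if $c'$ is small. The metric $4(1+|x|^2)^{-2}\exp(h)$ extends to a metric of class $\mathcal C$ on $\Sp^n$, and its Weyl tensor is nonzero at each $x_i$. The gluing result, applied at each $x_i$, gives an unbounded sequence in $\mathcal M_p$.\qed

\section{Appendix A: The reduced function and its estimates}

Hadamard's parametrix construction shows that, near the diagonal, the Green's function of $g_\xi$ has the form
\begin{equation}\label{had}
\sum_{0\le2l<n-2}\mathsf a_l(x,y)\dist(x,y)^{2l+2-n}+\mathsf a_*(x,y)\log\dist(x,y)+\mathsf b(x,y).
\end{equation}
The functions $\mathsf a_l$ and $\mathsf a_*$ are smooth, and their Taylor coefficients at the origin are universal polynomials in those of $h$. The function $\mathsf b$ is Lipschitz, and $\mathsf b(0,0)$ is smooth in $\xi$.

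In particular $G/\Gamma=e^{O(|x|+|y|)}$ in $B_1\times B_1$. On $\{|x|\le\frac34|y|\}$, the function $(G-\Gamma)(\cdot,y)$ is $O(|y|^{3-n})$, and its image under $L_g$ is $O(|y|^{1-n})$. The interior gradient estimate gives $\nabla_x(G/\Gamma)=O(1)$ for $|x|\le\frac12|y|$. This proves the first line of (\ref{green}). The second line is the gradient estimate for the positive solution $G(\cdot,y)$.

\begin{proof}[Proof of Proposition \ref{LS}]
Let $U_P=\G[\rho_P]$. We have $\Gamma[\,|y|U_\e^p]\le C\e U_\e$. So (\ref{green}), with the variables exchanged, gives for bounded $\varphi$
$$\G[\rho_P\varphi]=\begin{cases}\dfrac{G(x,0)}{\Gamma(x,0)}\big(\Gamma[U_\e^p\varphi]+O(\e)U_\e\big)&\mbox{in }B_1,\\[3mm]
G(\cdot,\xi)\big(\int U_\e^p\varphi+O(\e)\int U_\e^p\big)&\mbox{in }M\setminus B_1 .\end{cases}$$
Moreover,
$$\Gamma[U_\e^p]=U_\e,\qquad\Gamma[U_\e^pY_\e]=\tfrac1pU_\e Y_\e,\qquad\partial_\sigma\rho_P=\tfrac{n+2}2\rho_P\,\sigma\cdot Y_\e+O(\e)U_P^p .$$
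It follows that $U_P$ has the properties stated for $\tU$ in (a), with $\theta=1$. In the same way,
\begin{equation}\label{approx}
\G[U_P^p]=(1+O(\e))U_P,\qquad\int_M\Theta_PU_P=O(\e).
\end{equation}

Define $\mu$, $K$ and $\bar Y$ as in (b), using any function of the form $e^{O(\e)}U_P$ in place of $\tU$. The kernel of $K$ with respect to $\mu$ is symmetric and bounded by
$$C\left(\frac{\e\dist(x,y)}{(\e+r(x))(\e+r(y))}\right)^{2-n}.$$
This is bounded in $L^{\frac n{n-1}}(d\mu(y))$, uniformly in $x$ and $P$. Hence $\|K\varphi\|_\infty\le C\|\varphi\|_{L^n(\mu)}$.

We claim that, for small $\e$, the operator
\begin{equation}\label{lin}
(\varphi,\lambda)\mapsto\Big(\varphi-K(p\varphi+\lambda\cdot\bar Y),\ \int\bar Y\varphi\,d\mu\Big)
\end{equation}
on $L^\infty\times\R^{n+1}$ has a uniformly bounded inverse. It is Fredholm of index zero. So, if the claim fails, there are $\e\to0$ and $(\varphi,\lambda)$ of norm one whose images tend to zero. After rescaling, a weak$^*$ limit solves the homogeneous problem for $K_0\varphi=\Gamma[U^p\varphi]/U$, with $\bar Y=Y$. The kernel of $1-pK_0$ is spanned by the components of $Y$, which are the first spherical harmonics. So the limit is zero. Then $K\varphi\to0$ pointwise in the rescaled variable, and hence $\varphi\to0$ in $L^n(\mu)$. Thus $K\varphi\to0$ uniformly, and $\|\varphi\|_\infty+|\lambda|\to0$. This contradiction proves the claim.

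By (\ref{approx}) and the implicit function theorem, (\ref{LSeq}) has a solution $\tU=U_P(1+\varphi)$ with $\|\varphi\|_\infty+|\lambda|\le C\e$. For every $j$, $\e^j\nabla_P^j\rho_P$ and $\e^j\nabla_P^j\Theta_P$ are $O(U_P^p)$. Hence $\e^j\nabla_P^j\varphi$ and $\e^j\nabla_P^jf$ are bounded for every $j$. Interpolation on hyperbolic unit balls gives the following principle for functions of $P$:
\begin{equation}\label{interp}
\mbox{if }w=O(\e^s)\mbox{ and all }\e^j\nabla^jw\mbox{ are bounded, then }\e\nabla w=O(\e^{s'})\mbox{ for all }s'<s .
\end{equation}
Applied to $\varphi$, it completes the proof of (a).

The $L^1$ estimate in (b) follows by duality. Given $\varphi_0\in L^\infty$ and $e\in\R^{n+1}$, use (\ref{lin}) to solve
$$\varphi=K(p\varphi+\lambda''\cdot\bar Y+\varphi_0),\qquad\int\bar Y\varphi\,d\mu=e .$$
By the symmetry of $K$,
$$\int z\varphi_0\,d\mu+\lambda'\cdot e=\int\varphi\,\N\,d\mu\le C(\|\varphi_0\|_\infty+|e|)\,\|\N\|_{L^1(\mu)} .$$
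This proves (b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{fprop}(a)]
Write $\jb y=1+|y|$. Define $z(y)$ for $|y|\le1/\e$ by $\tU/\kappa_\xi=U_\e\,(1+z(x/\e))$, and put $z=0$ elsewhere. Then $|z|\le C\e\jb y$ and $|\log(1+z)|\le C$. By conformal covariance, (\ref{LSeq}) becomes
\begin{equation}\label{resc}
\begin{gathered}
1+z=\frac1U\int_{|y'|<1/\e}G^\e(y,y')\,U^p\big((1+z)^p+\lambda\cdot Y\big)dy'+O\big((\e\jb y)^{n-1}\big),\\
\int U^{p+1}Yz=O(\e^{n-1}),
\end{gathered}
\end{equation}
for $|y|\le1/\e$. Here $G^\e$ is the rescaled Green's function of $g_\xi$. The error terms account for the cutoff, the volume element and $M\setminus B_1$.

Give $h^{(i)}$ the weight $i$. Taylor expansion of (\ref{had}) yields
\begin{align*}
G^\e=\Gamma+\sum_{j=1}^{n-2}\e^jG_j&+\e^{n-2}\big(\mathsf a_*(0,0)\log(\e|y-y'|)+\mathsf b(0,0)\big)\\
&+O\big(\e^{n-1}|\log\e|\,(\jb y+\jb{y'})^{n-1}\,\Gamma\big).
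\end{align*}
Here $|G_j|\le C(\jb y+\jb{y'})^j\Gamma$. The kernel $G_j$ is a universal polynomial of weight $j$ in the $h^{(i)}$, and $\mathsf a_*(0,0)$ is one of weight $n-2$.

We use two facts. First, for $i,j\ge0$ with $i+j<n$,
$$\int_{\R^n}(\jb y+\jb{y'})^i\,\Gamma(y,y')\jb{y'}^jU^p(y')\,dy'\le C\jb y^{i+j}U(y).$$
This is seen by splitting the integral at $|y'|=|y|/2$ and $|y'|=2|y|$. Second, the Euclidean version of (\ref{lin}) is invertible on $\jb y^sL^\infty\times\R^{n+1}$ for $0<s<n$. Indeed, $K_0$ maps $\jb y^sL^\infty$ into $\jb y^{(s-1)^+}L^\infty$ and is locally smoothing. So it is compact, and the kernel of $1-pK_0$ consists of bounded functions.

We now expand $(z,\lambda)$ by induction on the order. Suppose that the expansion is known up to order $j-1\le n-3$, with remainder $O(|\log\e|(\e\jb y)^j)$. In (\ref{resc}), move the Euclidean linear part to the left. Every term on the right which involves $(z,\lambda)$ then carries an extra factor $O(\e\jb y+\e\jb{y'})$. So the right side is known up to order $j$, and the two facts give the expansion up to order $j$. For $|y|>1/\e$ the required error bounds are trivial. The outcome is
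$$z=\sum_{j=1}^{n-2}\e^jz_j+\e^{n-2}\log\e\;z_*+O\big(\e^{n-1}|\log\e|\jb y^{n-1}\big).$$
For $j\le n-3$, $z_j=O(\jb y^j)$ is a universal polynomial of weight $j$ in the $h^{(i)}$. Likewise $z_*=O(\jb y^{n-2})$ is one of weight $n-2$. The term $z_{n-2}=O(\jb y^{n-2}\log(2\jb y))$ is such a polynomial plus a multiple of $\mathsf b(0,0)$.

Insert this in
$$f=-\int U^{p+1}\big((1+z)^{p+1}-1\big)\,dy+O(\e^{n-1}).$$
Since $\jb y^{n-1}U^{p+1}$ is integrable, we obtain the stated expansion with $\mathcal R=O(\e^{n-1}|\log\e|)$. The bound for $\nabla\mathcal R$ follows from (\ref{interp}).

The coefficients $f_j$, $j\le n-3$, and $f_*$ are $O(n)$-invariant polynomials in the $h^{(i)}$, of weights $j$ and $n-2$. They have no linear terms. Indeed, an invariant linear form is the inner product with an invariant tensor $c_1|x|^iI+c_2|x|^{i-2}x\otimes x$. The conditions $h^{(i)}x=0$ and $\operatorname{tr}h^{(i)}=0$ force $c_1=c_2=0$.

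So every monomial has at least two factors. Each factor satisfies $|h^{(i)}|\e^i\le C\sqrt E$, and hence $f_j\e^j=O(E)$. In $f_*\e^{n-2}$, a monomial is $O(\e^{1/2}E)$ unless it consists of exactly two factors of weight $\frac{n-2}2$. In that case it is $O(E/|\log\e|)$. This proves (a).
\end{proof}

After one differentiation, each monomial still contains a factor $h^{(i)}$. The same argument therefore gives
\begin{equation}\label{gradf}
\e|\nabla f|=o(\sqrt E).
\end{equation}

\begin{proof}[Proof of Proposition \ref{fprop}(b)]
Let $\Q(w)=\int w(-L_gw)\big/\|w\|_{L^{p+1}}^2$, and let $\Q_0$ be the value of the Euclidean quotient at $U$. By (\ref{LSeq}),
$$\Q(\tU)=n(n-2)\Big(\int_M\tU^{p+1}\Big)^{2/n}=\Q_0-(c_n+o(1))f,\qquad c_n>0 .$$

We use the following result of Brendle \cite{B1}; see \cite{BC} for a parallel account on manifolds with boundary. Let $s>0$ be small, and let $\chi_s$ be a radial cutoff function which equals $1$ on $B_s$ and is supported in $B_{2s}$. Let $G_\xi\sim|x|^{2-n}$ be the Green's function of $g_\xi$ with pole $\xi$. Then there is a test function
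$$\varphi=\kappa_\xi\big(\chi_s(U_\e+w)+(1-\chi_s)\e^{\frac{n-2}2}G_\xi\big),\qquad|\partial^\beta w|\le C_\beta\sum_{j=2}^{n_0}|h^{(j)}|(\e+|x|)^{j-|\beta|}U_\e,$$
such that, as $\e\to0$,
\begin{align*}
\Q(\varphi)\le\Q_0&-c\sum_{j=2}^{n_0}|h^{(j)}|^2\e^{2j}|\log\e|^{\vartheta_j}\\
&-\e^{n-2}\Big(\mathcal I(\xi,s)-Cs^{2n_0+4-n}-C_s\sum_{j=2}^{n_0}|h^{(j)}|-o(1)\Big).
\end{align*}
Here $\mathcal I(\xi,s)$ is a flux integral over $\partial B_s$, which is continuous in $\xi$. If $h^{(j)}(\xi)=0$ for all $j\le n_0$, then $\mathcal I(\xi,s)$ converges, as $s\to0$, to a positive multiple of the ADM mass of $G_\xi^{4/(n-2)}g_\xi$.

If $h^{(j)}(\bar\xi)\ne0$ for some $j\le n_0$, the first sum dominates near $(\bar\xi,0)$. Otherwise the mass at $\bar\xi$ is positive, by the positive mass theorem. Since $2n_0+4>n$, we can then fix $s$ with $\mathcal I(\bar\xi,s)>Cs^{2n_0+4-n}$. In both cases,
$$\Q(\varphi)\le\Q_0-cE\qquad\mbox{near }(\bar\xi,0).$$

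It remains to compare $\Q(\varphi)$ with $\Q(\tU)$. Both $\varphi$ and $\tU$ differ from $\chi U_\e$ by $o(1)$ in $H^1$. The bound on $w$ gives $\int\Theta_P\varphi=O(\sqrt E)$. So we can write
$$(1+o(1))\varphi=\tU+\varphi_1+\varphi_2,$$
where $\varphi_1$ is a linear combination of the $\partial_\sigma\tU$ with $\|\varphi_1\|_{H^1}=O(\sqrt E)$, and $\varphi_2=o(1)$ satisfies $\int\tU^p\varphi_2=0$ and $\int\Theta_P\varphi_2=0$.

By (\ref{LSeq}), $\Q'(\tU)\varphi_2=0$. By (\ref{gradf}), $\Q'(\tU)\varphi_1=o(E)$. The usual nondegeneracy estimates at a concentrated standard solution (see \cite{R}) give
$$\Q''(\tU)(\varphi_2,\varphi_2)\ge c\|\varphi_2\|_{H^1}^2,\qquad\|\Q''(\tU)(\varphi_1,\cdot)\|=o(\|\varphi_1\|_{H^1}).$$
Since $\Q''$ is uniformly continuous near $\tU$, Taylor's formula yields $\Q(\varphi)\ge\Q(\tU)-o(E)$. Hence $f\ge cE$.
\end{proof}

\section{Appendix B: A Liouville type lemma}

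Let $\Sigma\subset\R^n$ be a ball or a half-space, and let $H\subset\R^{n+1}_+$ be the open hyperbolic half-space above it. We use $\varrho$, $d$, $G_\Sigma$ and $u^*$ as in the proof of Proposition \ref{refl}. For a half-space, $\varrho$ is the distance to the boundary.

\begin{lem}\label{liou}
Let $u>0$ be superharmonic on $\R^n$, with $-\Delta u\ge n(n-2)u^p$ and with equality in $\Sigma$. Suppose that $\hat u=\varrho^{\frac{n-2}2}u$ is bounded in $\Sigma$. Let $0\le\zeta_0\le Ce^{\theta d(o,\cdot)}u$, for some $o\in\Sigma$ and $0<\theta<1$. Suppose that $\zeta=G_\Sigma[pu^{p-1}\zeta_0]$ satisfies $\zeta\ge\zeta_0$ and $\zeta\not\equiv0$. Then one of the following holds:

(i) $u$ is a standard solution with parameter in $H$;

(ii) in $\Sigma$ we have $u\le u^*$ and $\zeta_0=\zeta>0$, and $u$ agrees there with a standard solution whose parameter lies on the hyperbolic hyperplane $\partial H$.
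\end{lem}

\begin{proof}
By conformal invariance we may assume that $\Sigma=B_1$. Let $\mathcal L=-\Delta-n(n+2)u^{p-1}$.

\medskip\noindent{\bf Step 1.} This step is a form of Schoen's convexity of balls \cite{S}, and we prove it by a convexity argument as in Pacella \cite{P}. For a ball $B'\Subset\Sigma$, let $u'$ be the Kelvin transform of $u$ in $\partial B'$. The function $u'-u$ is smooth near $\partial B'$ and vanishes on it. In $B'$, in the sense of measures,
$$\mathcal L(u'-u)\ge n(n-2)\big(u'^p-u^p-pu^{p-1}(u'-u)\big)\ge0 .$$
Suppose that the first Dirichlet eigenvalue of $\mathcal L$ is nonpositive on some such $B'$. After shrinking $B'$, we may assume that it is zero. Testing with the first eigenfunction gives $u'=u$. Then $u$ is a smooth solution on $\R^n$, and (i) holds by \cite{CGS}.

Otherwise the maximum principle gives $u'\ge u$ in every $B'$. Letting $B'$ increase to $\Sigma$, we get $u^*\ge u$. Now take for $B'$ the hyperbolic balls centered at an arbitrary point $o\in\Sigma$, and differentiate at $\partial B'$. With $d=d(o,\cdot)$, the result is
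$$\psi_o:=\varrho^{-\frac{n-2}2}\Big(\tfrac{n-2}2\cosh d\ \hat u+\sinh d\ \partial_d\hat u\Big)\ge0 .$$
For $o=0$ this function is $x\cdot\nabla u+\frac{n-2}2u$. By conformal invariance, $\mathcal L\psi_o=0$ for every $o$. Since $o$ is arbitrary, $|\nabla\hat u|\le\frac{n-2}2\hat u$ in the hyperbolic metric.

\medskip\noindent{\bf Step 2.} \emph{For every $c>0$ there is $c'>0$ such that $|\nabla\hat u|\le(\frac{n-2}2-c')\hat u$ on $\{\hat u\ge c\}$.}
If not, apply hyperbolic isometries and pass to a limit. This produces a positive solution in $\Sigma$, again called $u$, such that $\hat u$ is bounded and $|\nabla\hat u|\le\frac{n-2}2\hat u$, with equality at some point. Use a half-space model $\{x_n>0\}$ in which $\nabla\hat u$ points upward at that point. Then $\partial_nu\le0$, with equality at an interior point. The strong maximum principle gives $\partial_nu\equiv0$. So $\hat u=x_n^{\frac{n-2}2}u$ is unbounded, which is a contradiction.

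In particular $\psi_o>0$ in $\Sigma$, and $\psi_o\ge c'u\cosh d$ on $\{\hat u\ge c\}$.

\medskip\noindent{\bf Step 3.} \emph{The function $\zeta$ is a multiple of $\psi_o$, for every $o$.}
Estimate (\ref{tail}) holds for $u$ with the weight $e^{\theta d}$. Hence $\zeta\le Ce^{\theta d}u$, and we can choose $c>0$ so that
\begin{equation}\label{half}
G_\Sigma[pe^{\theta d}u^p]\le\tfrac12e^{\theta d}u\qquad\mbox{on }\{\hat u<c\}.
\end{equation}
On $\{\hat u\ge c\}$ we have $\zeta/\psi_o\le Ce^{(\theta-1)d}$. So this ratio attains a maximum $A$ there; if the set is empty, put $A=0$. Let $\zeta_1=(\zeta-A\psi_o)^+$. Since $\psi_o\ge G_\Sigma[pu^{p-1}\psi_o]$, we have $\zeta_1\le G_\Sigma[pu^{p-1}\zeta_1]$. Also $\zeta_1=0$ on $\{\hat u\ge c\}$. By (\ref{half}), the supremum of $\zeta_1/(e^{\theta d}u)$ is at most half of itself, so $\zeta_1=0$.

As $\zeta\not\equiv0$, we have $A>0$. The function $A\psi_o-\zeta$ is nonnegative, has an interior zero, and satisfies
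$$\mathcal L(A\psi_o-\zeta)=n(n+2)u^{p-1}(\zeta-\zeta_0)\ge0 .$$
By the strong maximum principle, $\zeta_0=\zeta=A\psi_o>0$.

\medskip\noindent{\bf Step 4.} Use the hyperboloid model of $\Sigma$, with its Lorentz product $\langle\cdot,\cdot\rangle$. Then
$$\varrho^{\frac{n-2}2}\psi_o(x)=-\langle o,Z(x)\rangle,\qquad Z(x)=\tfrac{n-2}2\hat u(x)\,x+\nabla\hat u(x).$$
By Step 2, $Z(x)$ is timelike. By Step 3, all the functions $\psi_o$ are proportional. So $Z(x)$ is a positive multiple of a fixed point $o_0$ of the hyperboloid. This says that
$$\nabla\log\hat u=-\tfrac{n-2}2\nabla\log\cosh d(o_0,\cdot).$$
In the ball model centered at $o_0$, it follows that $u$ is a constant multiple of $U$ in $\Sigma$. The equation shows that the constant is $1$. Thus (ii) holds.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{AM} A. Ambrosetti and A. Malchiodi, A multiplicity result for the Yamabe problem on $S^n$, J. Funct. Anal. 168 (1999), 529--561.
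\bibitem{BiM} E. Bierstone and P. D. Milman, Resolution of singularities in Denjoy--Carleman classes, Selecta Math. (N.S.) 10 (2004), 1--28.
\bibitem{B1} S. Brendle, Convergence of the Yamabe flow in dimension 6 and higher, Invent. Math. 170 (2007), 541--576.
\bibitem{B2} S. Brendle, Blow-up phenomena for the Yamabe equation, J. Amer. Math. Soc. 21 (2008), 951--979.
\bibitem{BC} S. Brendle and S.-Y. S. Chen, An existence theorem for the Yamabe problem on manifolds with boundary, J. Eur. Math. Soc. 16 (2014), 991--1016.
\bibitem{BM} S. Brendle and F. C. Marques, Blow-up phenomena for the Yamabe equation II, J. Differential Geom. 81 (2009), 225--250.
\bibitem{BW} S. Brendle and Y. Wang, A dimension descent scheme for the positive mass theorem in arbitrary dimension, arXiv:2604.08473.
\bibitem{CGS} L. Caffarelli, B. Gidas and J. Spruck, Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth, Comm. Pure Appl. Math. 42 (1989), 271--297.
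\bibitem{D} O. Druet, Compactness for Yamabe metrics in low dimensions, Int. Math. Res. Not. 2004, no. 23, 1143--1191.
\bibitem{GS} B. Gidas and J. Spruck, Global and local behavior of positive solutions of nonlinear elliptic equations, Comm. Pure Appl. Math. 34 (1981), 525--598.
\bibitem{GL} L. Gong and Y. Y. Li, Conformal metrics of constant scalar curvature with unbounded volumes, arXiv:2406.06898.
\bibitem{GLM} L. Gong, Y. Y. Li and A. Matos, On the sharp vanishing order of the Weyl tensor at a blow-up point for the Yamabe equation in all dimensions, arXiv:2611.33646.
\bibitem{H} L. H\"ormander, The Analysis of Linear Partial Differential Operators I, Springer, 1983.
\bibitem{K} I. Kaplansky, Maximal fields with valuations, Duke Math. J. 9 (1942), 303--321.
\bibitem{KMS} M. A. Khuri, F. C. Marques and R. M. Schoen, A compactness theorem for the Yamabe problem, J. Differential Geom. 81 (2009), 143--196.
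\bibitem{LP} J. M. Lee and T. H. Parker, The Yamabe problem, Bull. Amer. Math. Soc. 17 (1987), 37--91.
\bibitem{LZ2} Y. Y. Li and L. Zhang, Compactness of solutions to the Yamabe problem. II, Calc. Var. Partial Differential Equations 24 (2005), 185--237.
\bibitem{LZ3} Y. Y. Li and L. Zhang, Compactness of solutions to the Yamabe problem. III, J. Funct. Anal. 245 (2007), 438--474.
\bibitem{LZhu} Y. Y. Li and M. Zhu, Yamabe type equations on three dimensional Riemannian manifolds, Commun. Contemp. Math. 1 (1999), 1--50.
\bibitem{M1} F. C. Marques, A priori estimates for the Yamabe problem in the non-locally conformally flat case, J. Differential Geom. 71 (2005), 315--346.
\bibitem{M2} F. C. Marques, Blow-up examples for the Yamabe problem, Calc. Var. Partial Differential Equations 36 (2009), 377--397.
\bibitem{P} F. Pacella, Symmetry results for solutions of semilinear elliptic equations with convex nonlinearities, J. Funct. Anal. 192 (2002), 271--282.
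\bibitem{PC} S. Prie\ss-Crampe, Der Banachsche Fixpunktsatz f\"ur ultrametrische R\"aume, Results Math. 18 (1990), 178--186.
\bibitem{R} O. Rey, The role of the Green's function in a non-linear elliptic equation involving the critical Sobolev exponent, J. Funct. Anal. 89 (1990), 1--52.
\bibitem{S} R. Schoen, On the number of constant scalar curvature metrics in a conformal class, in Differential Geometry: A Symposium in Honor of Manfredo do Carmo, Longman, 1991, 311--320.
\bibitem{TW} T. Todorov and R. Wolf, Hahn field representation of A. Robinson's asymptotic numbers, in Nonlinear Algebraic Analysis and Applications, Cambridge Scientific Publishers, 2004.
\end{thebibliography}
\end{document}
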